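\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\TP}{\mathcal{T}}
\newcommand{\DC}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Rtp}{R_{\mathrm{tp}}}
\newcommand{\gst}{g_{\mathrm{st}}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem*{regthm}{Regularity Theorem}
\newtheorem*{hatthm}{Hatcher's Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
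\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\title[The Smale conjecture with polynomial bounds]{The Smale conjecture with polynomial bounds\\ for geometric curvature energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the Smale conjecture. Every $k$-parameter family of embedded two-spheres of unit area in $\R^3$, with integral Menger curvature or tangent-point energy at most $E$, can be contracted to a round sphere while the energy stays below a polynomial in $E$. The polynomial depends on $k$ and on the energy, but not on the family. The same holds for the reciprocal of the reach. For hyperspheres of dimension at least five, no computable bound exists even when $k=0$.

The main step is a Schoenflies theorem for families, with polynomial estimates. It also shows that every $k$-parameter family of diffeomorphisms of $\Sp^3$ can be deformed into $O(4)$ with only a polynomial increase of the $C^2$-norms.
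\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}
In this paper, we estimate how much geometric curvature energy is needed to contract a family of embedded two-spheres in $\R^3$. Kolasi\'nski, Strzelecki and von der Mosel \cite{KSM} proved that submanifolds with bounded energy and size form a compact set up to translations. They deduced that this set meets finitely many isotopy classes and contains a minimiser in each of them. Their work leaves open what a sublevel set looks like \emph{inside} one class. For spheres in $\R^3$ there is a single class, by Alexander's theorem \cite{Al}, and it is contractible by Hatcher's proof of the Smale conjecture \cite{Ha}. One of the hopes behind self-repulsive energies, going back to the work of Freedman, He and Wang on unknots \cite{FHW}, is that such contractions can be carried out with control of the energy.

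In high dimensions this fails badly. Nabutovsky \cite{Na} showed that, for $m\ge5$, the loss of reach needed to make an embedded $m$-sphere in $\R^{m+1}$ round is not bounded by any computable function of the initial reach. For $m=4$, Lishak and Nabutovsky \cite{LN} showed that it exceeds every tower of exponentials of fixed height, and they asked what happens in $\R^3$ and $\R^4$. Questions of this kind belong to Gromov's programme of quantitative topology; see \cite{Gr,CDMW}. We prove that in $\R^3$ the loss is polynomial, for families of any fixed dimension.

Let us recall the energies of \cite{KSM}, for a closed Lipschitz surface $\Sigma\subset\R^3$. Put
\[
\DC(x_0,\dots,x_3)=\frac{\mathrm{vol}\,(\mathrm{conv}\{x_0,\dots,x_3\})}{\diam\{x_0,\dots,x_3\}^4},
\qquad
\Rtp(x,y)=\frac{|x-y|^2}{2\dist(y,x+T_x\Sigma)} .
\]
For $l\in\{1,\dots,4\}$, with all integrals taken with respect to area, define
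\[
\E_p^l(\Sigma)=\int_{\Sigma^l}\sup_{x_l,\dots,x_3\in\Sigma}\DC^p,\qquad
\TP_p(\Sigma)=\int_{\Sigma^2}\Rtp^{-p},\qquad
\TP_p^G(\Sigma)=\int_\Sigma\sup_{y\in\Sigma}\Rtp(\cdot,y)^{-p}.
\]
Here $\E_p^4$, in which no supremum occurs, is the integral Menger curvature, and $\TP_p$ is the tangent-point energy. The scale-invariant exponents are $p_0=2l$, $4$ and $2$, respectively. The reach of a $C^1$ surface is $\inf\Rtp$; see \cite[Thm.~4.18]{Fe}.

Let $\mathcal S^\E(E)$ be the set of embedded Lipschitz two-spheres in $\R^3$ of area $1$ with $\E(\Sigma)\le E$. Let $\mathcal S(N)$ be the set of embedded $C^1$ two-spheres in the closed unit ball with reach at least $1/N$. Both sets carry the Hausdorff metric. Throughout, $P$ denotes a compact polyhedron of dimension at most $k$.

\begin{introthm}[\textbf{contraction with polynomial energy}]\label{thm:energy}
Let $\E\in\{\E_p^l,\TP_p,\TP_p^G\}$ and $p>p_0(\E)$. There is $\kappa=\kappa(k,\E,p)$ such that, for all $E\ge2$, every continuous map $P\to\mathcal S^\E(E)$ is homotopic in $\mathcal S^\E(E^\kappa)$ to a constant map whose value is a round sphere.
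\end{introthm}

\begin{introthm}[\textbf{contraction with polynomial reach}]\label{thm:reach}
There is $\kappa=\kappa(k)$ such that, for all $N\ge2$, every continuous map $P\to\mathcal S(N)$ is homotopic in $\mathcal S(N^\kappa)$ to a constant map whose value is a round sphere.
\end{introthm}

The bounds depend neither on $P$ nor on the modulus of continuity of the map. Thus every homotopy class, and every reduced homology class, of degree at most $k$ that is present at energy $E$ has disappeared by energy $E^\kappa$.

The original form of the Smale conjecture also holds with polynomial bounds. Let $\Diff_N(\Sp^3)$ be the set of smooth diffeomorphisms $f$ with $\|f\|_{C^2},\|f^{-1}\|_{C^2}\le N$, with the $C^\infty$ topology.

\begin{introthm}[\textbf{polynomial Smale conjecture}]\label{thm:diff}
There is $\kappa=\kappa(k)$ such that, for all $N\ge2$, every continuous map $P\to\Diff_N(\Sp^3)$ is homotopic in $\Diff_{N^\kappa}(\Sp^3)$ to a map into $O(4)$.
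\end{introthm}

For $k=0$ this is a polynomial version of Cerf's theorem \cite{Ce}.

\begin{rem*}
We use Hatcher's theorem and do not reprove it. We make no attempt to estimate $\kappa$, and we do not know whether the degree of the bounds can be made independent of $k$. Our results do not decide whether non-round local minimisers exist, which is the precise question asked in \cite{LN}. They show that such minimisers can be at most polynomially deep.
\end{rem*}

The proofs of the Smale conjecture by Hatcher \cite{Ha} and by Bamler and Kleiner \cite{BK} give no estimates of this kind. The closest quantitative results we know concern a single object. Dynnikov \cite{Dy} and Lackenby \cite{La1,La2} simplify a diagram of the unknot, or of any fixed link type, with polynomial control. Fletcher and Markovic \cite{FM} factor a diffeomorphism of a sphere into bilipschitz maps of small distortion, but these factors need not be smooth. We are not aware of earlier bounds for families.

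\subsection{The strategy of the proofs and a Schoenflies theorem for families}
All three theorems follow from the next one.

\begin{introthm}[\textbf{polynomial parameterisations}]\label{thm:param}
For all $k$ and $s$ there are $r$ and $\kappa$ with the following property. Let $N\ge2$, and let $B_u$, $u\in P$, be a $C^\infty$-continuous family of compact domains in the ball of radius $N$ in $\R^3$, each bounded by a smooth sphere. Assume that these spheres have reach at least $1/N$ and that their second fundamental forms have $C^r$-norm at most $N$. Then there is a continuous family of diffeomorphisms $e_u\colon\D^3\to B_u$ with $\|e_u\|_{C^s},\|e_u^{-1}\|_{C^s}\le N^\kappa$.
\end{introthm}

The arguments of Alexander, Cerf and Hatcher cut a sphere along horizontal circles. The enclosed ball is then rebuilt from simple pieces by sums and \emph{differences}. Each difference drags along whatever lies in the subtracted piece. Since the pieces can be deeply nested, the distortions multiply, and one should expect exponential bounds at best.

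We remove the differences by gluing an abstract ball $H$ to $B$, chosen so that the horizontal circles of $\partial B$ bound discs in $H$. Each component of a horizontal section of $B$ is a planar domain, so these discs close it up to a two-sphere. Hence $M=B\cup H$ is an ordinary connected sum along a tree. Three further steps give the estimates.
\begin{enumerate}[label=(\arabic*)]
\item We modify the height function so that, for each parameter, only boundedly many small regions are nearly critical at any one time.
\item We shrink all level spheres of $M$ to bounded size, at polynomial cost. The summands then have bounded complexity, and Hatcher's theorem gives them uniformly controlled conformally flat structures.
\item These structures are local, so gluing them accumulates no loss. Their developing map $M\to\Sp^3$ can have exponential distortion. An explicit formula from convex geometry corrects it to a map of polynomial distortion.
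\end{enumerate}
The formula in (3), applied in dimension two, is also the tool for (2).

Several ingredients are borrowed. Conformally flat structures and Kuiper's developing map \cite{Ku} were used to standardise connected sums by Marques \cite{Ma} and in \cite{BK}. The approach to Smale's theorem on $\Diff(\Sp^2)$ \cite{Sm} through the Beltrami equation is due to Earle and Eells \cite{EE}. Step (1) is related to Thurston's jiggling \cite{Th}.

Section~\ref{sec:prelim} fixes conventions, and Section~\ref{sec:round} contains the correction formula. Step (2) occupies Sections~\ref{sec:thin} and~\ref{sec:hatcher}. In Section~\ref{sec:cap} we carry out (1), construct $H$ and prove Theorem~\ref{thm:param}. The other theorems are deduced in Section~\ref{sec:contr}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Bounded and tame objects}
A \emph{family} of manifolds $M_u$, $u\in P$, is a fibre bundle over $P$ with compact smooth fibres. Families of functions, metrics and so on are smooth on each fibre and continuous in $u$ for the $C^\infty$ topology. We often omit $u$. No estimates are made in the direction of $P$, so partitions of unity on $P$ cost nothing.

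We write $C$ and $c$ for positive constants that do not depend on $N$, $P$, $u$ or the family. A constant is \emph{absolute} if it depends on nothing at all. A number is \emph{bounded} if it is at most $C$, and \emph{tame} if it is at most $N^C$. A tensor or a map is bounded (tame) if its $C^r$-norm is. For diffeomorphisms we require the same of the inverse. The whole proof loses a number of derivatives that depends only on $k$. We therefore start with $r$ large and let it decrease without comment.

A metric has \emph{bounded geometry} if its curvature tensor and reciprocal injectivity radius are bounded. If there is a boundary, we also bound its second fundamental form and the reciprocal width of a normal collar. A metric is \emph{tame} if these quantities and the volume are tame. For two metrics we write
\[
h\approx g\ \text{ if $h$ and $h^{-1}$ are bounded with respect to $g$},\qquad h\sim g\ \text{ if they are tame}.
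\]
These relations are preserved by convex combinations with bounded, respectively tame, coefficients. A \emph{uniform neighbourhood} is a $c$-neighbourhood. A \emph{round} metric is one isometric to the standard metric $\gst$ of the unit sphere.

\subsection{Two known theorems}

\begin{hatthm}[\cite{Ha}]
The inclusion $O(4)\to\Diff(\Sp^3)$ is a homotopy equivalence.
\end{hatthm}

\begin{regthm}[{\cite[Section 1.2]{KSM}}]
Let $\E$ and $p$ be as in Theorem~\ref{thm:energy}, let $\alpha=1-p_0/p$, and suppose $\E(\Sigma)\le E$. In the ball of radius $c_1E^{-1/(p-p_0)}$ about any $x\in\Sigma$, the surface is a $C^{1,\alpha}$ graph over $T_x\Sigma$, and the derivative of the graph function has H\"older constant at most $c_2E^{1/p}$. The constants $c_1,c_2$ depend only on $\E$ and $p$.
\end{regthm}

By \cite[Thm.~3]{KSM}, Hausdorff convergence in $\mathcal S^\E(E)$ or $\mathcal S(N)$ implies $C^1$ convergence.

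\subsection{A selection lemma}
The next lemma is an elementary variant of Michael's theorem \cite{Mi}. The structures in it will be metrics or M\"obius structures.

\begin{lem}[\textbf{selection}]\label{lem:select}
For $u\in P$, let $O_0(u)\subset\dots\subset O_{3k}(u)$ be nonempty sets of structures on $M_u$. Assume that
\begin{enumerate}[label=\rm(\alph*)]
\item each inclusion $O_i(u)\subset O_{i+1}(u)$ is null-homotopic;
\item each point of $P$ has a neighbourhood, with a trivialisation of the family over it, in which $O_i(u)\subset O_{i+1}(u')$ for all $i,u,u'$.
\end{enumerate}
Then there is a continuous family of structures with values in $O_{3k}(u)$.
\end{lem}

\begin{proof}
Triangulate $P$ so that each simplex lies in a neighbourhood as in (b). At the vertices choose elements of $O_0$. Suppose the family is defined over the $j$-skeleton, with values in $O_{3j}$. On the boundary of a $(j+1)$-simplex with barycentre $b$, it gives a map into $O_{3j+1}(b)$. This map extends over the simplex with values in $O_{3j+2}(b)$, which is contained in $O_{3j+3}(u)$ for each $u$ in the simplex.
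\end{proof}

\section{M\"obius structures and round metrics}\label{sec:round}

Let $M$ be diffeomorphic to $\Sp^d$, $d\in\{2,3\}$. A \emph{M\"obius structure} on $M$ is a diffeomorphism $\phi\colon M\to\Sp^d$, given up to composition with M\"obius transformations of either orientation. Every atlas with M\"obius transition maps develops to such a $\phi$ \cite{Ku}. Hence M\"obius structures can be glued from local pieces.

We call the round metrics $\phi^*\gst$ the \emph{frames} of the structure. In a flat M\"obius chart they are the metrics
\begin{equation}\label{eq:frames}
(\alpha+\beta\cdot x+\gamma|x|^2)^{-2}|dx|^2,\qquad 4\alpha\gamma-|\beta|^2=1,\quad\alpha>0 .
\end{equation}
So the frames form the hyperboloid model of hyperbolic space $\mathbb H^{d+1}$, in a Minkowski space with coordinates $(\alpha,\beta,\gamma)$. The structure is \emph{bounded} with respect to a metric $g$ if each point has a uniform neighbourhood on which some frame is $\approx g$.

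\begin{lem}[\textbf{correction of the developing map}]\label{lem:round}
To a metric $g$, a M\"obius structure and a probability measure $\mu$ on $M$ one can assign a round metric $\rho$, continuously and naturally under diffeomorphisms, with the following property. If $g$ has bounded geometry and the structure is bounded, then $\rho$ is a bounded tensor with respect to $g$, and
\begin{equation}\label{eq:lower}
\rho\ge c\,\mu(B(p,c))^2\,g\qquad\text{at each }p\in M.
\end{equation}
The constants do not depend on the volume of $M$.
\end{lem}

\begin{proof}
\emph{Step 1: choosing a frame.} By \eqref{eq:frames}, for each $p$ there is exactly one frame $y_p$ whose volume form agrees with that of $g$ to first order at $p$. Let $o$ be the frame obtained by normalising the Minkowski vector $\int_M y_q\,dV_g(q)$. It lies in the convex hull of the $y_q$. Choose $\phi$ with $\phi^*\gst=o$, and put $r_p=|\det D\phi(p)|^{1/d}$.

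Under the hypotheses, $y_p\approx g$ on $B(p,c)$, and $q\mapsto y_q$ is $C$-Lipschitz as a map into $\mathbb H^{d+1}$. View $\mathbb H^{d+1}$ as the unit ball with centre $y_p$ and boundary $M$. We claim that every $y_q$ stays at a definite Euclidean distance from $p$. If $y_q$ were very close to $p$, then $M\setminus B(p,c)$ would have very small diameter in the frame $y_q$, so it could not contain $B(q,c)$. Then $\dist_g(p,q)\le 2c$, and $y_q$ would be at bounded hyperbolic distance from the centre. This is a contradiction.

Thus all $y_q$, and by convexity also $o$, avoid a half-space of definite size around $p$. The metric $o$ equals $y_p$ times the square of $(1-|o|^2)/|\cdot-o|^2$. After decreasing $c$, we conclude that
\begin{equation}\label{eq:koebe}
r_p^{-2}\phi^*\gst\approx g\ \text{ on }B(p,c),\qquad e^{-Cn}\le r_p\le C,
\end{equation}
where $n\ge1$ is any upper bound for the volume of $M$. In particular $|D^j\phi(p)|\le Cr_p$ for $j\ge1$. Moreover,
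\begin{equation}\label{eq:rp}
r_p\le C\big(r_q+|\phi(p)-\phi(q)|\big)\qquad\text{for all }p,q.
\end{equation}
Indeed, $r_q\ge cr_p$ if $q\in B(p,c)$, and $|\phi(p)-\phi(q)|\ge cr_p$ otherwise.

\emph{Step 2: a support function.} For $x\in\R^{d+1}$ set
\[
\psi_q(x)=\big(r_q^2+|x-\phi(q)|^2\big)^{1/2},\qquad \psi=2+\int_M\psi_q\,d\mu(q).
\]
With $\nabla$ the gradient on $\Sp^d$, define
\begin{equation}\label{eq:X}
X(x)=\nabla\psi(x)+\psi(x)x,\qquad\Phi=\frac{X}{|X|},\qquad\rho=(\Phi\circ\phi)^*\gst .
\end{equation}
The differential $DX=\nabla^2\psi+\psi\,\mathrm{Id}$ maps $T_x\Sp^d$ to itself. The Euclidean derivatives satisfy $|D\psi_q|\le1$ and $D^2\psi_q\ge r_q^2\psi_q^{-3}$. Therefore
\begin{equation}\label{eq:DX}
DX\ge1+\int_Mr_q^2\psi_q^{-3}\,d\mu(q).
\end{equation}
Since $X\cdot x=\psi\ge2$ and $|\nabla\psi|\le1$, we have $|D\Phi\,v|\ge|DX\,v|/(2|X|)$. So $\Phi$ is a local diffeomorphism of $\Sp^d$, hence a diffeomorphism, and $\rho$ is round. The construction commutes with $O(d+1)$, so $\rho$ does not depend on the choice of $\phi$.

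Let $x=\phi(p)$. We have $|D^j\psi_q|\le C\psi_q^{1-j}$, and $cr_p\le\psi_q(x)\le C$ by \eqref{eq:rp}. Hence $|D^jX(x)|\le Cr_p^{-j}$. By the chain rule, $\Phi\circ\phi$ has bounded derivatives. For $q\in B(p,c)$ the integrand in \eqref{eq:DX} is at least $c/r_p$. Together with \eqref{eq:koebe}, this gives \eqref{eq:lower}.
\end{proof}

A metric $g$ on a two-sphere determines a M\"obius structure by uniformisation, and this structure depends continuously on $g$; see \cite{AB,EE}. It is bounded if $g$ has bounded geometry. To see this, use bounded isothermal coordinates and the bound for the Schwarzian derivative of a univalent function \cite[Ch.~II]{Le}. We denote the resulting round metric by $\RR(g,\mu)$, and by $\RR(g)$ if $\mu$ is the normalised volume. By symmetry, $\RR(\lambda^2g)=g$ when $g$ is round and $\lambda$ is constant.

On a circle, we let $\RR(g,\mu)$ be the metric with length element $2\pi\mu$. The conclusions of Lemma~\ref{lem:round} then hold whenever $\mu$ has a bounded positive density, with \eqref{eq:lower} replaced by the corresponding pointwise bound in terms of that density.

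\begin{lem}[\textbf{dependence on a parameter}]\label{lem:speed}
Let $g_t$ be metrics on a circle or a two-sphere, with bounded geometry, bounded $t$-derivatives and volume at most $n$, where $n\ge1$. Then the derivatives of $\RR(g_t)$ in $t$ and in space are at most $Cn^C$.
\end{lem}

\begin{proof}
The case of the circle is immediate. For the sphere, it suffices to estimate at $t=0$. Let $\phi_0$ be the map from Step~1 for $g_0$, and let $\nu_t$ be the Beltrami coefficient of $(\phi_0)_*g_t$. The curve $t\mapsto\nu_t\in L^\infty$ has bounded derivatives. The map $\phi_t=w^{\nu_t}\circ\phi_0$ uniformises $g_t$, where $w^\nu$ is the quasiconformal map with coefficient $\nu$ that fixes $0,1,\infty$.

For $\|\nu\|_\infty\le c/n$, the map $w^\nu$ is close to the identity and uniformly H\"older continuous with exponent $1-2c/n$. Since $r_q\ge e^{-Cn}$, this gives
\[
|w^\nu(x)-w^\nu(x')|\le C(r_q+|x-x'|)\qquad\text{for all }x,x',q .
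\]
In a stereographic chart with pole far from $x$ and $x'$, the difference $w^\nu(x)-w^\nu(x')$ is holomorphic in $\nu$ \cite{AB}. Cauchy's estimates yield, at $t=0$,
\begin{equation}\label{eq:cauchy}
\big|\partial_t^j\big(\phi_t(p)-\phi_t(q)\big)\big|\le Cn^C\big(r_q+|\phi_0(p)-\phi_0(q)|\big),
\end{equation}
and likewise $|\partial_t^j\phi_t|\le Cn^C$. The map $\phi_t$ is holomorphic in local isothermal coordinates for $g_t$, and these can be chosen with bounded dependence on $t$. A second use of Cauchy's estimates shows that \eqref{eq:cauchy} also holds after differentiation in $p$.

Taking $p=q$, we see that the derivatives of $\log r_q$ in $q$ and $t$ are at most $Cn^C$. By \eqref{eq:frames}, $|\partial_t^jy_q|\le Cn^C|y_q|$, where $|\cdot|$ is the Euclidean norm in the Minkowski coordinates given by $\phi_t$. At $t=0$ the vector $\int y_q\,dV$ lies on the time axis, so its Minkowski length is comparable to $\int|y_q|\,dV$. Hence the frame $o_t$ has derivatives at most $Cn^C$. Composing $\phi_t$ with M\"obius maps that centre $o_t$ therefore preserves all the estimates.

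Finally, $X\circ\phi$ is an average of polynomials in $\phi(p)$, $\psi_q$ and $(\phi(p)-\phi(q))/\psi_q$. By \eqref{eq:cauchy}, the derivatives of these quantities are at most $Cn^C$.
\end{proof}

Now let $F$ be a function on a manifold of dimension $d\in\{2,3\}$. We call the components of its level sets \emph{leaves}. Consider a region made up of regular leaves that are spheres. A metric there is \emph{cylindrical} if, near each leaf, it is a product $dF^2+\gst$.

Let $h$ be any metric, and let $\lambda\ge1$ be a function of $F$ such that $\lambda^2h$ has bounded geometry on each leaf. Give each leaf the round metric $\rho=\RR(\lambda^2h|_{\rm leaf})$. There are vector fields $\eta$ with $\eta F=1$ whose flow preserves $\rho$, and any two differ by Killing fields of the leaves. Choose the one for which $\eta-\nabla F/|\nabla F|^2$ is $L^2(\rho)$-orthogonal to the Killing fields. Let $\Cyl_\lambda(h)$ be the cylindrical metric with leaf metric $\rho$ and unit normal $\eta$.

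\begin{cor}[\textbf{cylindrical metrics}]\label{cor:cyl}
If $h$, $F$, $1/|dF|$ and $\lambda$ are tame, then $\Cyl_\lambda(h)\sim h$. If $h$ has bounded geometry and $dF$, $1/|dF|$, $\lambda$ and the volumes of the leaves are bounded, then $\Cyl_\lambda(h)\approx h$.
\end{cor}

\begin{proof}
Identify nearby leaves by the flow of $\nu=\nabla F/|\nabla F|^2$. Lemmata~\ref{lem:round} and~\ref{lem:speed} estimate $\rho$, $\rho^{-1}$ and their derivatives; in the first case, rescale $t$ by a tame factor beforehand. The field $Y=\eta-\nu$ solves $\mathcal L_Y\rho=-\mathcal L_\nu\rho$ on each leaf. Elliptic estimates for the Killing operator of the round sphere then control $Y$ and its derivatives.
\end{proof}

\section{Sweeps and thin metrics}\label{sec:thin}

Let $M_u$ be a family of closed manifolds of dimension $d\in\{2,3\}$, with tame metrics $g$. Suppose we are given functions $F$, vector fields $\xi$, and a closed subset $Z$ of the total space. A \emph{unit slab} is a set $F^{-1}[t,t+1]$. In each fibre, for $s>0$, we define three sets:
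\begin{itemize}
\item $\Omega(Z,s)$ is the preimage under $F$ of the open $s$-neighbourhood of $F(Z)$;
\item $Z^s$ is the union of the orbit segments of $\xi$ in $\Omega(Z,s)$ that meet $Z$ and have duration at most $s$;
\item $Z\langle s\rangle$ is the union, over $z\in Z$, of the components of $\{|F-F(z)|\le s\}$ that contain $z$.
\end{itemize}

\begin{defin}[\textbf{sweeps}]
The triple $(F,\xi,Z)$ is an \emph{$(A,L)$-sweep} if the following conditions hold in each fibre.
\begin{enumerate}[label=(S\arabic*)]
\item $F$ is tame, $|dF|\ge N^{-C}$ outside $Z$, and every leaf that misses $Z$ is a sphere.
\item $F(Z)$ lies within distance $A$ of a set that has at most $k+1$ points in each interval of length $L$.
\item On $\Omega(Z,L)$, the field $\xi$ and its local flow for times $|t|\le L$ are tame, and $\xi F=1$ outside $Z$.
\item There is a uniform neighbourhood $U$ of $Z^L$ on which $g$ has bounded geometry and $dF$ and $\xi$ are bounded. The part of $U$ in any unit slab has bounded volume.
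\end{enumerate}
\end{defin}

The numbers $A$ and $L$ will depend only on $k$, and the other constants may depend on them. By (S2), the components of the closed $s$-neighbourhood of $F(Z)$ have length at most
\begin{equation}\label{eq:length}
2(k+1)(A+s),
\end{equation}
provided this number is less than $L$.

\begin{rem}[\textbf{thickening}]\label{rem:thick}
Let $Z'$ be a sufficiently small closed neighbourhood of $Z$ in the total space. Since $P$ is compact, each fibre $Z'_u$ lies as close as we wish to $Z_{u'}$, for some $u'$ as close as we wish to $u$. Hence $(F,\xi,Z')$ is an $(A+1,L-1)$-sweep. We call $Z'$ a \emph{thickening} of $Z$. Any bounds known near $Z$ persist near a small enough thickening in the same way. Several small thickenings in succession count as one.
\end{rem}

\begin{prop}[\textbf{thin metrics}]\label{prop:thin}
For all $A$ and $\ell$ there is $L=L(k,A,\ell)$ with the following property. Given an $(A,L)$-sweep, one can thicken $Z$ and find a family of metrics $h\sim g$ such that
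\begin{enumerate}[label=\rm(\roman*)]
\item $h$ has bounded geometry, $dF$ is $h$-bounded, and every component of a unit slab has bounded $h$-volume;
\item $\xi$ is $h$-bounded on $\Omega(Z,\ell)$, and $h\approx g$ on a uniform neighbourhood of $Z^\ell$;
\item $h$ is cylindrical outside $Z\langle2\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the sets $O_i$.} Let $i$ run from $-1$ to $3k$. Put
\[
\ell_{3k}=\ell+10,\qquad\ell_i=10(k+1)(\ell_{i+1}+A+3),\qquad L=\ell_{-1}+1 .
\]
Choose thickenings $Z_{-1}\supset\dots\supset Z_{3k}$ of $Z$, each a neighbourhood of the next. Choose small constants $\delta_{-1}>\dots>\delta_{3k}$, each small compared with the previous one. Let $\Omega_i=\Omega(Z_i,\ell_i)$, and let $U_i$ be the $\delta_i$-neighbourhood of $Z_i^{\ell_i}$.

Let $O_i(u)$ consist of the metrics $h\sim g$ on $M_u$ with the following properties. On $\Omega_i$, the metric $h$ has bounded geometry, $dF$ and $\xi$ are $h$-bounded, and each component has bounded volume. On $U_i\cap\Omega_i$ we have $h\approx g$. The constants in these conditions are fixed successively and increase with $i$.

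For fixed $N$, the metrics in $O_i(u)$ and their inverses are uniformly bounded with respect to $g$. A small enough change of $g$, $F$ and $\xi$ is therefore small for all of these metrics at once. For nearby $u,u'$ we also have $\Omega_{i+1}(u')\subset\Omega_i(u)$ and $U_{i+1}(u')\subset U_i(u)$. This proves condition (b) of Lemma~\ref{lem:select}. In the next two steps we fix $u$ and $i$ and prove (a).

\emph{Step 2: reduction to one level.} Let $[a,b]$ be a component of the closed $(\ell_{i+1}+2)$-neighbourhood of $F(Z_{i+1})$. By \eqref{eq:length}, $b-a\le\ell_i/5$. Put $W=F^{-1}[a,b]$ and $S=F^{-1}(a)$. The level $S$ is a union of spheres.

Let $\Theta\subset S$ be the set of points whose forward orbit meets $\overline U_{i+1}$ within time $b-a$. Choose bounded cut-off functions $\chi_0,\chi_1$ on $S$, supported in the $\delta_{i+1}$-neighbourhood of $\Theta$ in $S$. We require $\chi_0=1$ near $\Theta$, and $\chi_1=1$ on a uniform neighbourhood of $\spt\chi_0$. The orbits that start in $S\setminus\Theta$ cross $W$ with $\xi F=1$. Define a smooth function $\chi$ on $W$ by transporting $\chi_0$ along these orbits and setting $\chi=1$ elsewhere. Then $\chi=1$ on $U_{i+1}\cap W$.

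Following a point of $\spt\chi$ backwards, we reach $Z$ or $\spt\chi_0$ within time $b-a$. Since $\ell_{i+1}+2(b-a)<\ell_i$, condition (S4) and Gronwall's inequality show that a uniform neighbourhood of $\spt\chi\cup\spt\chi_1$ lies in $U_i$. This is where $\delta_{i+1}$ must be small compared with $\delta_i$.

Call a metric $\rho\sim g|_S$ on $S$ \emph{admissible} if it has bounded geometry, its components have bounded volume, and $\rho\approx g|_S$ on a uniform neighbourhood of $\spt\chi_0$. Transport $\rho$ along the orbits and put
\[
h[\rho]=\chi g+(1-\chi)(dF^2+\rho)\qquad\text{on }W,
\]
where $\xi$ is the unit normal for the product metric. By (S3), $h[\rho]\sim g$. By (S4), $h[\rho]\approx g$ on a uniform neighbourhood of $\spt\chi$, and elsewhere $h[\rho]$ is a product. By the volume bound in (S4), $\spt\chi$ has bounded volume, and only boundedly many spheres of $S$ meet $\Theta$. Each of the other spheres sweeps out a whole component of $W$. Hence $h[\rho]$ satisfies the conditions of $O_{i+1}$ on $W$.

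If $h\in O_i$, then $h|_S$ is admissible. Since $\xi$ is $h$-bounded, we also have $h[h|_S]\approx h$.

\emph{Step 3: contracting the level metrics.} We treat each sphere of $S$ separately. For a metric $\gamma$ on it, let $\mu$ be the mean of two probability measures: the normalised volume of $\gamma$, and the normalisation of $\chi_1\,dV_g$. Omit the second one if the sphere misses $\Theta$. Write $\RR'(\gamma)=\RR(\gamma,\mu)$ and $\lambda_\eps=(\chi_1+\eps)^{-1}$. Starting from $\rho=h|_S$ with $h\in O_i$, follow in turn the three paths
\begin{align*}
&(1-s)\rho+s\,\RR'(\lambda_1^2\rho),&&0\le s\le1,\\
&\RR'(\lambda_\eps^2\rho),&&1\ge\eps\ge\eps_0,\\
&\RR'\big(\lambda_{\eps_0}^2((1-s)\rho+s\,g|_S)\big),&&0\le s\le1,
\end{align*}
where $\eps_0=N^{-C}$.

If $C$ is large, every argument of $\RR'$ above has bounded geometry. Near $\spt\chi_1$ this holds because $\rho\approx g|_S$ and $1/\lambda_\eps$ is a bounded function. Elsewhere we magnify either a metric of bounded geometry, or a tame metric by the factor $1/\eps_0$. These arguments also have tame volume, and they are $\approx g|_S$ where $\chi_1=1$. On that set $\mu$ has density at least $c$. By Lemma~\ref{lem:round}, all the values of $\RR'$ are admissible. The same lemma gives $\RR'(\lambda_1^2\rho)\approx\rho$, because the volume is bounded in that case.

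We have found a path $\rho_s$ of admissible metrics, depending continuously on $h$, from $h|_S$ to a metric independent of $h$. Let $\beta$ be a bounded cut-off function of $F$, supported inside the slabs $W$ and equal to $1$ on $\Omega(Z_{i+1},\ell_{i+1}+1)$. First join $h$ linearly to $\beta\,h[\rho_0]+(1-\beta)h$. Then follow
\[
\beta\,h[\rho_s]+(1-\beta)\big((1-s)h+sg\big),\qquad0\le s\le1 .
\]
This contracts $O_i$ in $O_{i+1}$. The final metric is defined without reference to $h$. So the case $i=-1$ also shows that $O_0$ is nonempty.

\emph{Step 4: the necks.} Lemma~\ref{lem:select} gives a family $h\in O_{3k}$. Let $Z'$ be a thickening of $Z$ inside the interior of $Z_{3k}$. Choose a tame function $\lambda\ge1$ of $u$ and $F$ that equals $1$ on $\Omega(Z',\ell+5)$ and equals $N^C$ outside $\Omega(Z_{3k},\ell+8)$. Choose an $h$-bounded cut-off function $\beta$ that equals $1$ on $Z\langle1\rangle$ and vanishes outside $Z'\langle2\rangle$. Both functions exist locally in $u$, and hence globally by a partition of unity. By Corollary~\ref{cor:cyl}, the metric
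\[
\beta h+(1-\beta)\Cyl_\lambda(h)
\]
is $\sim h$ everywhere and $\approx h$ on $\Omega(Z',\ell+5)$. It therefore satisfies (i)--(iii) for $Z'$.
\end{proof}

\section{Swept three-spheres}\label{sec:hatcher}

This section contains our only use of Hatcher's theorem.

\begin{prop}[\textbf{round metrics on swept spheres}]\label{prop:sphere}
For each $A$ there is $L=L(k,A)$ with the following property. If a family of three-spheres with tame metrics $g$ carries an $(A,L)$-sweep, then it carries a family of round metrics $\rho\sim g$.
\end{prop}

\begin{proof}
Take $L$, $h$ and $Z$ from Proposition~\ref{prop:thin}, with $\ell=6k+10$. It suffices to find a family of M\"obius structures that are bounded with respect to $h$. Indeed, $h$ has tame volume, so Lemma~\ref{lem:round}, with $\mu$ the normalised volume, then gives $\rho\sim h\sim g$.

\emph{Step 1: reduction to bounded pieces.} A cylinder is conformal to $\R^3\setminus\{0\}$. So $h$ defines a M\"obius atlas wherever it is cylindrical. Choose thickenings $Z_{-1}\subset\dots\subset Z_{3k}$, each a neighbourhood of the previous one, and put $\Omega_i=\Omega(Z_i,5+2i)$. Let $O_i(u)$ be the set of M\"obius structures that are bounded by a constant $C_i$ and agree with the cylindrical one outside $\Omega_i$.

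Near any $u_0$, we can trivialise the family so that $F$ and $h$ are preserved over the levels at distance at least $5/2$ from $F(Z_{u_0})$. This gives condition (b) of Lemma~\ref{lem:select}.

Fix $u$ and $i$. Let $W$ be a component of the preimage of the closed $(6+2i)$-neighbourhood of $F(Z_i)$. By \eqref{eq:length} and Proposition~\ref{prop:thin}, $W$ has bounded geometry and bounded volume, and its boundary spheres have cylindrical collars. Close up each of them with a fixed rotationally symmetric cap. The result $\widehat W$ is a three-sphere, by the theorems of Alexander and Smale \cite{Al,Sm}. The caps together with the collars form a union $D$ of boundedly many disjoint balls, each with a standard metric and M\"obius atlas.

Let $\mathcal M$ be the space of M\"obius structures on $\widehat W$ that extend the atlas on $D$. We need two facts, with uniform constants: $\mathcal M$ contains a bounded element, and each bounded subset of $\mathcal M$ contracts within a larger bounded subset. Applied to all pieces $W$ at once, they show that $O_0$ is nonempty and that (a) holds.

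\emph{Step 2: $\mathcal M$ is weakly contractible.} The restriction map
\[
\Diff(\widehat W,\Sp^3)\to\Emb(D,\Sp^3)
\]
is a fibration \cite{Pa}. The inclusion of the M\"obius embeddings into $\Emb(D,\Sp^3)$ is a weak equivalence. Indeed, shrinking the balls shows that both spaces are equivalent to the configuration space of points with orthonormal bases. So the space of diffeomorphisms that are M\"obius on $D$ is nonempty, and its inclusion into $\Diff(\widehat W,\Sp^3)$ is a weak equivalence. This space is a principal bundle over $\mathcal M$ for the M\"obius group, which retracts onto $O(4)$. By Hatcher's theorem, the inclusion of a fibre is a weak equivalence. Hence $\mathcal M$ is weakly contractible.

\emph{Step 3: uniformity.} By Cheeger--Gromov compactness \cite[Ch.~11]{Pe}, each $\widehat W$ is boundedly diffeomorphic to one of finitely many models, by a map that nearly matches the isometric parameterisations of the balls $D$. A small isotopy makes it match them exactly. So we may assume that $(\widehat W,D)$ is a fixed model. Any one element of $\mathcal M$ is then bounded.

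A bounded subset of $\mathcal M$ is precompact in the norm with one derivative less, and for that norm $\mathcal M$ completes to a Banach manifold. A small homotopy therefore moves the subset into the image of a finite polyhedron in $\mathcal M$, namely the nerve of a fine cover. By Step~2 this polyhedron contracts in $\mathcal M$. The image of the contraction is compact, and hence bounded. Lemma~\ref{lem:select} now completes the proof.
\end{proof}

\section{Sweeping and capping a ball}\label{sec:cap}

Let $B_u$ be as in Theorem~\ref{thm:param}.

\begin{lem}[\textbf{separating the tangencies}]\label{lem:tower}
For each $L\ge1$ there is a family of tame diffeomorphisms from $B_u$ onto domains $B'_u\subset\R^2\times\R$ with the following properties. The spheres $\Sigma'_u=\partial B'_u$ have reach at least $c$ and bounded second fundamental form. The last coordinate $t$ is part of a $(5,L)$-sweep $(t,\xi,Z)$ of $\Sigma'_u$. In this sweep $\xi$ is bounded everywhere, and $|dt|\ge c$ outside $Z$.
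\end{lem}

\begin{proof}
After a tame magnification, $\Sigma_u=\partial B_u$ has bounded second fundamental form and reach at least $R_0$, a large absolute constant. Let $\nu$ be the absolute value of the vertical component of its unit normal. Put $\delta=1/100$.

\emph{Step 1: a timetable.} An \emph{event} is a point $e=(v,z_e)\in\Sigma_u$ with $v\in\Z^2$ and $\nu(e)>1/4$. Events move continuously with $u$. Two events on the same vertical line are at least $R_0/2$ apart. Number the vertical lattice lines that meet $\bigcup_uB_u$ by $i=1,\dots,n$, where $n$ is tame. Reserve the times $2L(i+n\Z)$ for the $i$-th line, and put $\eps=\delta/(16Ln)$.

Triangulate $P$ finely and order its vertices. We may assume that each event with $\nu\ge1/3$ at a point of a simplex persists over that simplex and moves by at most $\delta/8$. At a vertex of $P$, let $\tau_e$ be a time reserved for the line of $e$ that is nearest to $z_e/\eps$.

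Now let $u$ have barycentric coordinates $\lambda_0,\dots,\lambda_j$ with respect to vertices $u_0<\dots<u_j$. Cut $[0,n]$ into consecutive intervals $J_0,\dots,J_j$ of lengths $n\lambda_0,\dots,n\lambda_j$. For an event with $\nu\ge1/3$ on the $i$-th line, set
\[
\tau_e(u)=\sum_{m=0}^j\big|J_m\cap[i-1,i]\big|\;\tau_e(u_m).
\]
This is continuous in $u$, and $|\eps\tau_e-z_e|\le\delta/4$. All but at most $k$ lines use their reserved times. An interval of length $L$ contains at most one reserved time, and at most one $\tau_e$ from each line. So it contains at most $k+1$ of the times $\tau_e$.

\emph{Step 2: the moving surface.} Fix the following smooth functions.
\begin{itemize}
\item An odd function $\theta$, equal to $1$ on $[1,\infty)$, with $\theta'>0$ on $(-1,1)$.
\item A cut-off function $\varphi$, equal to $1$ on $[-1,1]$ and supported in $[-3,3]$, with $|\varphi'|\le1$.
\item A cut-off function $w$, equal to $0$ below $1/3$ and to $1$ above $1/2$.
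\end{itemize}
For $v\in\Z^2$, with the sum taken over the events above $v$, put
\[
a_v(t)=\eps t+\delta\sum_ew(\nu(e))\,\theta(t-\tau_e)\,\varphi(\eps t-z_e).
\]
Then $|a_v-\eps t|\le\delta$ and $a_v'\ge\eps/2$, and $a_v'$ is a bounded function. Moreover,
\begin{equation}\label{eq:jump}
\nu(e)\ge\tfrac12\ \text{ and }\ |a_v(t)-z_e|\le\delta/4\quad\Longrightarrow\quad|t-\tau_e|<1\ \text{ and }\ a_v'(t)\ge c .
\end{equation}
Indeed, in this case $|\eps(t-\tau_e)+\delta\theta(t-\tau_e)|\le\delta/2$. The two terms have the same sign, so $|\theta(t-\tau_e)|\le1/2$.

Triangulate the plane by the unit squares and their parallel diagonals. Let $b_v$ be the piecewise linear hat functions, mollified at a small absolute scale $\eps_1$. Define
\[
G(x,t)=\sum_va_v(t)\,b_v(x),\qquad\Psi(x,t)=(x,G(x,t)),\qquad B'_u=\Psi^{-1}(B_u).
\]
Since $\partial_tG\ge\eps/2$, the map $\Psi\colon B'_u\to B_u$ is a tame diffeomorphism. Its differential is a bounded tensor on $\R^3$.

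\emph{Step 3: tangencies.} The graph of $G(\cdot,t)$ has slope at most $1/10$. Given $x$, choose a vertex $v$ whose unmollified hat function is at least $1/3$ at $x$. Then $b_v(x)\ge1/4$, and all triangles within $\eps_1$ of $x$ contain $v$. Consequently, the tangent plane of the graph over $x$ passes within $C\eps_1$ of the point $(v,a_v(t))$.

Suppose that the graph meets $\Sigma_u$ over $x$, at an angle smaller than a small absolute constant. If $\eps_1$ and $1/R_0$ are small, then $(v,a_v(t))$ lies within $\delta/4$ of an event $e$ with $\nu(e)\ge1/2$. By \eqref{eq:jump}, $(x,t)$ lies within distance $2$ of $(v,\tau_e)$, and $\partial_tG(x,t)\ge c$.

Let $f$ be the signed distance to $\Sigma_u$. We have shown that, at each point of $\Sigma'_u$, either $|\nabla_x(f\circ\Psi)|\ge c$, or the point is within distance $2$ of such a $(v,\tau_e)$ and $|\partial_t(f\circ\Psi)|\ge c$. Also, $f\circ\Psi$ is a bounded function on a uniform neighbourhood of $\Sigma'_u$. This gives the bounds for the reach and the second fundamental form.

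Let $Z$ consist of the points of $\Sigma'_u$ within distance $5$ of $(v,\tau_e)$ for some event with $\nu(e)\ge1/3$. Let $\xi$ be the field $\nabla t/|\nabla t|^2$ on $\Sigma'_u$, cut off inside $Z$. Step~1 gives (S2) and the volume bound in (S4). The remaining conditions hold because all the data are bounded.
\end{proof}

Apply Proposition~\ref{prop:thin} to this sweep, with $d=2$ and a large $\ell$ to be fixed later. Let $h$ be the resulting metric on $\Sigma'_u$. The cap will be the conformal filling of $h$.

\begin{lem}[\textbf{the cap}]\label{lem:cap}
There is an absolute constant $A_1$ such that, if $\ell\ge A_1$, the following holds after thickening $Z$. There is a family of balls $H_u$ with $\partial H_u=\Sigma'_u$, with metrics $g_H$, functions $F_H$ extending $t$, and a closed set $Z_H\supset Z$, such that
\begin{enumerate}[label=\rm(\roman*)]
\item $g_H$ has bounded geometry and tame volume, $g_H\approx h$ on the boundary, and $g_H\sim\rho_H$ for a family of metrics $\rho_H$ isometric to the unit hemisphere;
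\item $dF_H$ is bounded; outside $Z_H$, the differentials of $F_H$ and of $F_H|_{\partial H}$ have length at least $c$; every leaf of $F_H$ that misses $Z_H$ is a disc;
\item $F_H(Z_H)$ lies within $A_1$ of $t(Z)$, and the part of $Z_H$ in any unit slab is covered by boundedly many unit balls.
\end{enumerate}
\end{lem}

\begin{proof}
Uniformisation identifies $(\Sigma'_u,h)$ with the equator of $\Sp^3$, up to M\"obius maps. These maps extend to the upper hemisphere. In this way we obtain a family of hemispheres $H_u$, and their doubles carry M\"obius structures.

\emph{Step 1: blocks.} Fix $u$ and a large absolute constant $A$. A level circle at height $t_0$ outside $Z\langle A\rangle$ is the middle circle of a flat cylinder of length $2(A-2)$, with coordinates $(t,\vartheta)$. The Schwarzian derivative of a univalent map of a long cylinder is close, in the middle, to that of the exponential map. So in a suitable M\"obius coordinate, the uniformisation is close to $e^{t-t_0+i\vartheta}$ for $|t-t_0|\le10$. Let $y$ be the corresponding upper half-space coordinate on $H$. We call $t_0+\log|y|$ the \emph{model function}. The model functions of nearby circles are $C^1$-close on their common layers. All these errors tend to zero as $A\to\infty$.

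Take all such circles at integer heights. The associated hemispheres $\{|y|=1\}$ are disjoint, and they cut $H$ into \emph{blocks}. Each block is the hyperbolic convex hull of its \emph{base}, by which we mean its intersection with $\Sigma'$. A \emph{neck} is a block between two consecutive circles of a cylinder. Let $Z_H$ be the union of the blocks that are not necks.

The base of a block in $Z_H$ meets $Z$ and lies in $Z\langle A+3\rangle$. By \eqref{eq:length} and Proposition~\ref{prop:thin}(i), every base has bounded area. Hence, for any point $p$ of a base, the frame $y_p$ of Section~\ref{sec:round} is $\approx h$ on the unit neighbourhood of that base. In this frame the block is a hemisphere with boundedly many round half-balls removed. Their boundary circles have radii and mutual distances at least $c$. The frames of adjacent blocks are at bounded distance from each other.

\emph{Step 2: the metric and the function.} Extend these frames to the double of $H$. Patch them by a partition of unity that varies only in the layers $|\log|y||<1/3$. This gives a symmetric conformal metric of bounded geometry. Its volume is tame, because the number of blocks is tame. Let $g_H$ be its restriction to $H$.

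On the necks and on these layers, define $F_H$ by patching the model functions. Correct the small error on $\Sigma'$ by adding a small extension of it. Extend $F_H$ over each remaining block with bounded derivatives, and with values within $1$ of the range of $t$ on its base. On the necks $F_H$ is $C^1$-close to the model function, which gives (ii). Statement (iii) holds with $A_1=A+5$.

\emph{Step 3: families.} The choices made at $u_0$ also work for all nearby $u$. Once $Z$ is thickened, we may assume that $Z_u$ contains the former $Z_{u_0}$, so that (iii) persists. Combine the local choices by a partition of unity on $P$ of multiplicity at most $k+1$. Let $Z_H$ be the union of the corresponding sets, taken over the closed supports.

Two blocks from different choices can meet only if their bases meet, since blocks are convex hulls of circle domains. So any two of the local metrics are $\approx$. Outside $Z_H$, all the local functions are close to the same model function. The estimates therefore survive the convex combination.

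Finally, apply Lemma~\ref{lem:round} to the double of $H$, with $\mu$ the normalised volume. By naturality, the reflection is an isometry of the resulting round metric. The restriction of this metric to $H$ is the required $\rho_H$.
\end{proof}

\begin{lem}[\textbf{gluing}]\label{lem:glue}
There is an absolute constant $A_2$ with the following property. If $\ell$ is large enough in terms of a given $L'$, then the three-spheres $M_u=B'_u\cup H_u$ carry tame metrics $g$ and an $(A_2,L')$-sweep. Moreover, $g$ is $\sim$ the Euclidean metric on $B'_u$, and $g\approx g_H$ on $H_u$.
\end{lem}

\begin{proof}
In each of $B'$ and $H$ choose a narrow bounded collar $\Sigma'\times[0,3]$, with coordinate $s$. We take the collar lines to lie in level sets, except near $Z$ in $B'$ and near $Z_H$ in $H$. This is possible by the lower bounds for the differentials along the boundary. Modify $t$ and $F_H$ near these exceptional sets so that they are independent of $s$ for $s\le2$. Gluing along the collars gives $M$ and a smooth function $F$. Being a union of two balls, $M$ is a three-sphere \cite{Al,Sm}.

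On both collars let $g=ds^2+h$ for $s\le1/2$. For $s\ge1$, and outside the collars, let $g$ be the Euclidean metric on $B'$ and $g_H$ on $H$. Interpolate convexly in between.

Extend $\xi$ from $\Sigma'$ as a product for $s\le2$. For $2\le s\le3$, interpolate to $\partial_t$ in $B'$. In $H$, interpolate to $\nabla F_H/|\nabla F_H|^2$, cut off near $Z_H$. Let $Z_M$ be the union of small closed neighbourhoods of $Z_H$ in $H$ and of $Z\times[0,3]$ in $B'$, chosen to contain all the exceptional sets. Then $\xi F=1$ outside $Z_M$.

A leaf that misses $Z_M$ consists of a planar domain in $B'$ and, by Lemma~\ref{lem:cap}(ii), one disc for each of its boundary circles. So it is a sphere, and (S1) holds. Condition (S2) follows from Lemma~\ref{lem:cap}(iii), with $A_2=A_1+10$.

For large $\ell$, the levels in $\Omega(Z_M,L')$ lie within $\ell-3$ of $t(Z)$. On these levels $\xi$ is $g_H$-bounded in $H$, by Proposition~\ref{prop:thin}(ii). It is also bounded in $B'$ for the Euclidean metric, and it is tangent to $\Sigma'$. Hence its flow is tame, which is (S3).

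For (S4), consider an orbit segment through $Z_M$. If it lies in $H$, then $g$, $dF$ and $\xi$ are bounded on a uniform neighbourhood of it. The same is true if it lies in $B'$ outside the collar $\{s<2\}$. Otherwise it lies in that collar, close to $Z^\ell\times[0,2]$. There $h$ is $\approx$ the induced metric, again by Proposition~\ref{prop:thin}(ii), so the same bounds hold. These segments have bounded length, and the part of $Z_M$ in each unit slab is covered by boundedly many small balls. This gives the volume bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
We fix the constants in the following order. First take $L'=L(k,A_2)$ from Proposition~\ref{prop:sphere}. Then take $\ell$ from Lemma~\ref{lem:glue}. Finally use $L=L(k,5,\ell)$ from Proposition~\ref{prop:thin} in Lemma~\ref{lem:tower}. We obtain a family of round metrics $\rho\sim g$ on $M_u$.

Let $z$ be the centre of the hemisphere $(H,\rho_H)$. Extend the polar coordinates of $\rho_H$ beyond $\partial H$ by a distance $N^{-C}$. In these coordinates, a tame radial diffeomorphism of $M$ takes $H$ onto the $\rho_H$-ball of radius $\eps=N^{-C}$ about $z$. Since $\rho\sim\rho_H$, for small $\eps$ this ball is star-shaped about $z$ with respect to $\rho$. Its boundary is then a tame graph in $\rho$-polar coordinates. A second tame radial diffeomorphism takes it onto the $\rho$-hemisphere with centre $z$.

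The composition maps $B'_u$ onto the opposite hemisphere. Pulling back, we get a family of hemisphere metrics on $B_u$ that are $\sim$ the Euclidean metric. Orthonormalise the standard basis of $\R^3$ at the centre of each. This singles out an isometry from the standard hemisphere to $B_u$, depending continuously on $u$. Identifying the standard hemisphere with $\D^3$ gives $e_u$.
\end{proof}

\section{Contractions of spheres and of diffeomorphisms}\label{sec:contr}

We start with the usual linearisation. Let $e\colon\D^3\to\R^3$ be a tame embedding with tame bilipschitz constant. Translate it so that $e(0)=0$. Then pass through the maps
\begin{equation}\label{eq:linearise}
x\mapsto e(sx)/s,\qquad1\ge s>0,
\end{equation}
to the linear map $De(0)$. Finally, deform the positive factor in the polar decomposition of $De(0)$ linearly to the identity. We call this the \emph{linearising isotopy}. It depends continuously on $e$ and ends in $O(3)$. All embeddings along it are tame, with tame bilipschitz constants. By Taylor's formula, the images of $\Sp^2$ have reach at least $N^{-C}$.

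\begin{lem}[\textbf{smoothing}]\label{lem:smooth}
There is an absolute $\eps_0>0$ with the following property. Let $\Sigma_u$ be a $C^1$-continuous family of spheres. Suppose that in each ball $B(x,R)$, $x\in\Sigma_u$, the sphere is a graph of slope at most $\eps_0$ over $T_x\Sigma_u$. Then there are uniformly bilipschitz isotopies $\Pi_s\colon\Sigma_u\to\R^3$, continuous in $u$, from the inclusions to maps onto a family of smooth spheres $\Sigma_u^*$. The spheres $R^{-1}\Sigma^*_u$ have reach at least $c$ and bounded second fundamental form. At corresponding points,
\begin{equation}\label{eq:pointwise}
\DC[\Pi_s\Sigma]\le C\big(\DC[\Sigma]+R^{-1}\big),\qquad\Rtp^{-1}[\Pi_s\Sigma]\le C\big(\Rtp^{-1}[\Sigma]+R^{-1}\big).
\end{equation}
\end{lem}

\begin{proof}
Mollify the signed distance to $\Sigma$ at scale $R/10$. In $B(x,R/4)$, the result $f$ differs from the signed distance to $x+T_x\Sigma$ by at most $C_j\eps_0R^{1-j}$ in the $j$-th derivative. So $\Sigma^*=f^{-1}(0)$ has the stated bounds and lies within $C\eps_0R$ of $\Sigma$.

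Let $\pi$ be the nearest point projection onto $\Sigma^*$, and put $\Pi_s=(1-s)\,\mathrm{id}+s\pi$. On $\Sigma$, the map $\Pi_s-\mathrm{id}$ has Lipschitz constant at most $C\eps_0$, and $\Pi_1$ maps onto $\Sigma^*$. Moreover,
\[
\Pi_s(y)-\Pi_s(x)=D\Pi_s(x)(y-x)+O(|x-y|^2/R)\qquad\text{for }x,y\in\Sigma,
\]
with $|D\Pi_s|\le C$. Inserting this into the definitions of $\DC$ and $\Rtp$ gives \eqref{eq:pointwise} for tuples of diameter at most $R$. For larger tuples, both left-hand sides are at most $C/R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
Apply Lemma~\ref{lem:smooth} with $R=c/N$. By \eqref{eq:pointwise}, the reach stays above $c/N$. Parameterise the balls bounded by the smoothed spheres using Theorem~\ref{thm:param}, and apply the linearising isotopy. This contracts the family to the unit sphere, through spheres of reach at least $N^{-C}$ inside a ball of radius $N^C$. To remain in the unit ball, first shrink the family by the factor $N^{-C}$ and carry out the contraction at that scale.
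\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Put $N=E$, and let the constants depend on $\E$ and $p$ as well. By the Regularity Theorem, Lemma~\ref{lem:smooth} applies with $R=cE^{-1/(p-p_0)}$. The spheres are connected and have area $1$, so their diameters are at most $C/R$. Translate their barycentres to the origin.

By \eqref{eq:pointwise} and a change of variables, the energy during the smoothing is at most $C(E+R^{-p})$. Then continue as in the previous proof. A surface of reach $\varrho$ satisfies $\Rtp^{-1}\le1/\varrho$. It also satisfies $\DC\le C/\varrho$, because a quadruple of diameter $d$ lies within $d^2/\varrho$ of a tangent plane. So the energy remains tame along the whole contraction. The areas lie between $N^{-C}$ and $N^C$. Rescaling each sphere to area $1$ therefore changes its energy by a tame factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
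\emph{Step 1: reduction to the ball.} Mollifying at scale $N^{-C}$, we may assume that the family $f_u$ is tame. Let $q$ be the south pole. After composing with a family in $O(4)$, which can be undone at the end, we may assume that $f_u(q)=q$ and that $Df_u(q)$ is positive and symmetric.

Compose with the maps $x\mapsto Tx/|Tx|$, where $T=Df_u(q)^{-s}\oplus1$ and $0\le s\le1$. This deforms $Df_u(q)$ to the identity. A linear interpolation, cut off at scale $N^{-C}$, then makes $f_u$ the identity near $q$. Finally, conjugate by conformal dilations until $f_u$ is the identity on a uniform neighbourhood of the southern hemisphere. All these homotopies are tame. We now regard $f_u$ as a diffeomorphism of $\D^3$ that is the identity near the boundary.

\emph{Step 2: a path in $\Diff(\D^3)$.} Let $f_{u,s}$, $0\le s\le1$, be the linearising isotopy from $f_u$ to $Q_u\in O(3)$. The balls $f_{u,s}(\D^3)$ equal $\D^3$ for $s=0$ and $s=1$. So they form a family over the $(k+1)$-dimensional polyhedron obtained from $P\times[0,1]$ by collapsing $P\times\{0,1\}$ to a point. Theorem~\ref{thm:param} gives tame parameterisations $e_{u,s}$ such that $e_{u,0}=e_{u,1}=e$ is independent of $u$. Then
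\[
j_{u,s}=e\circ e_{u,s}^{-1}\circ f_{u,s}
\]
is a tame homotopy in $\Diff(\D^3)$ from $f_u$ to $Q_u$.

\emph{Step 3: extension to $\Sp^3$.} Let $j$ be one of these maps, and let $\phi=j|_{\Sp^2}$. Use collar coordinates $(x,\tau)$, with $\tau$ the distance to the boundary. A cut-off at scale $N^{-C}$ changes $j$ near the boundary to $(\phi(x),a(x)\tau)$, where $a>0$ is its normal derivative. On a still thinner collar, change $a(x)\tau$ monotonically to $\tau$. These modifications are tame and continuous in $j$, and they leave $f_u$ and $Q_u$ unchanged.

Apply Corollary~\ref{cor:cyl}, with $\lambda=N^C$, to the metric $dt^2+(1-t)\phi^*\gst+t\gst$ on $\Sp^2\times[0,1]$. We get round metrics $\rho_t$ from $\phi^*\gst$ to $\gst$. The flow $\eta_t$ of the normal field consists of isometries from $\rho_0$ to $\rho_t$, so it is tame. Thus $\phi\circ\eta_t^{-1}$ is a tame isotopy, with tame speed, from $\phi$ to an element of $O(3)$. It is constant when $\phi\in O(3)$.

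Make this isotopy stationary near its ends. Use it to extend $j$ over a collar in the southern hemisphere, and extend over the rest by the final orthogonal map. The extensions of the $j_{u,s}$ form a tame homotopy in $\Diff(\Sp^3)$ from $f_u$ to $Q_u\oplus1\in O(4)$.
\end{proof}

\end{document}
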